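\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathscr A}}
\newcommand{\cE}{{\mathscr E}}
\newcommand{\cF}{{\mathscr F}}
\newcommand{\cH}{{\mathscr H}}
\newcommand{\cM}{{\mathscr M}}
\newcommand{\cN}{{\mathscr N}}
\newcommand{\cO}{{\mathscr O}}
\newcommand{\cP}{{\mathscr P}}
\newcommand{\cU}{{\mathscr U}}
\newcommand{\cV}{{\mathscr V}}
\newcommand{\cW}{{\mathscr W}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
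\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title{Modular vector bundles with any even number of moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,h)$ be a general polarized HK variety of type $\Kum_n$, where $n\ge 2$ and the degree and divisibility of $h$ are arbitrary. We prove that for every $m\ge 1$ some moduli space of slope stable modular vector bundles on $(X,h)$ has a connected component which is a smooth projective HK variety of type $K3^{[m]}$. The bundles come from Fourier--Mukai transforms of stable bundles on a $K3$ surface contained in a generalized Kummer variety. We also prove that every HK manifold of type $K3^{[n]}$, $\Kum_n$ or OG10, projective or not, carries stable modular vector bundles with $c_1=0$ and arbitrarily many moduli. These results extend O'Grady's theorem on modular sheaves with many moduli beyond type $K3^{[2]}$, and they need no congruence condition on the polarization.
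\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
\subsection{Background and motivation}
On a polarized $K3$ surface, moduli spaces of stable vector bundles give hyperk\"ahler (HK) varieties of every even dimension. On a general polarized HK variety of higher dimension it is already difficult to produce stable bundles that move. O'Grady~\cite[Theorem~1.2]{OG24} proved that a general polarized $(X,h)$ of type $K3^{[2]}$ has moduli spaces of slope stable modular bundles with an irreducible component of dimension $2a^2+2$, for infinitely many $a$. His theorem omits the polarizations of divisibility $1$ with $q_X(h)\equiv 2\pmod 8$. Later~\cite{OG26} he found irreducible components of moduli spaces of projective bundles, again on fourfolds of type $K3^{[2]}$, whose normalizations are HK manifolds of type $K3^{[a^2+1]}$.

Other constructions give moduli spaces of bounded dimension. Bottini~\cite{Bot} obtained manifolds of type OG10 from bundles on fourfolds of type $K3^{[2]}$. Using Markman's hyperholomorphic Fourier--Mukai kernels~\cite{Mar24}, Bignami, Buelli, Mac\'ias Tarr\'io, Vacca and Zuliani~\cite{BB} found smooth components of dimension $2n$ on varieties of type $K3^{[n]}$. Analogous kernels have been constructed by Hartlieb and Shah~\cite{HS} for type OG10, and by Donovan, Wang and Zhang~\cite{DWZ} for type $\Kum_n$. Tautological bundles~\cite{KRZ} do come in large families, but they live on Hilbert schemes and on generalized Kummer varieties themselves. Thus in these works an unbounded number of moduli on a general HK variety of dimension greater than $2$ occurs only for type $K3^{[2]}$.

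We show that the number of moduli is unbounded for the types $K3^{[n]}$, $\Kum_n$ and OG10. For type $\Kum_n$ we recover the picture familiar from $K3$ surfaces: every even dimension is attained by a smooth compact connected component.

\subsection{Main results}
Let $X$ be a HK manifold with Beauville--Bogomolov--Fujiki form $q_X$. We call a cohomology class \emph{invariant} if it remains a Hodge class on all deformations of $X$. The discriminant of a vector bundle $\cF$ is $\Delta(\cF)=c_1(\cF)^2-2\rk(\cF)\ch_2(\cF)$. If it is invariant then $\cF$ is modular, see~\cite[Subsection~7.1]{OG24}.

Let $w=(r,l,s)$ be a mock Mukai vector with $s$ invariant, and let $\omega$ be a K\"ahler class. We denote by $M_w(X,\omega)$ the moduli space of $\omega$ slope stable vector bundles $\cF$ with $(\rk(\cF),c_1(\cF),\Delta(\cF))=w$, with its natural, possibly non reduced, structure. We say that $\omega$ is \emph{$w$-generic} if it is orthogonal to no $\xi\in\NS(X)$ with $-{\mathsf a}(w)\le q_X(\xi)<0$. Here ${\mathsf a}(w)$ is the deformation invariant constant of~\cite[Subsection~2.6]{OG24}. Type $K3^{[1]}$ means a $K3$ surface.

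\begin{thm}\label{thm:kummer}
Let $X$ be a HK manifold of type $\Kum_n$, $n\ge 2$, let $h\in\NS(X)$ be a primitive class, and let $m\ge 1$. There exists a mock Mukai vector $w=(r,l,s)$, with $l\in\ZZ h$ and $s$ invariant, such that for every $w$-generic K\"ahler class $\omega$ the space $M_w(X,\omega)$ has a connected component which is a HK manifold of type $K3^{[m]}$. The parallel transport of $w$ has the same property on every deformation of $(X,h)$.
\end{thm}

\begin{thm}\label{thm:many}
Let $X$ be a HK manifold of type $K3^{[n]}$, $\Kum_n$ or OG10, with $n\ge2$, and let $k\ge 1$. There exists a mock Mukai vector $w=(r,0,s)$, with $s$ invariant, such that for every $w$-generic K\"ahler class $\omega$ the space $M_w(X,\omega)$ has an irreducible component of dimension at least $k$. The parallel transport of $w$ has the same property on every deformation of $X$.
\end{thm}

In a moduli space of polarized HK varieties, $h$ fails to be $w$-generic only on finitely many Noether--Lefschetz divisors. Hence we get the following.

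\begin{crl}
Let $(X,h)$ be general in any component of the moduli space of polarized HK varieties of type $K3^{[n]}$, $\Kum_n$ or OG10. For a prescribed $k$, there is an irreducible component of dimension at least $k$ of a moduli space of $h$ slope stable modular vector bundles on $X$. For type $\Kum_n$ and a prescribed $m\ge1$, there is a connected component which is a smooth projective HK variety of type $K3^{[m]}$. (The meaning of ``general'' depends on $k$ and $m$.)
\end{crl}

\begin{rmk}
Smooth components of $M_w(X,\omega)$ are holomorphic symplectic~\cite{Ver96a}, so Theorem~\ref{thm:kummer} realizes all possible positive dimensions. If $\omega$ is a polarization, our components are also connected components of the Gieseker--Maruyama moduli space, since they are open and compact.

Theorem~\ref{thm:many} gives only a lower bound for the dimension. One would like to have it for every deformation type. We reduce this to the existence of a single non trivial family (Proposition~\ref{prp:amplify}), but we do not construct such a family for type OG6, or for an unknown type.
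\end{rmk}

Here is an outline of the proofs. Section~\ref{sec:hyper} contains the tools from Verbitsky's theory, and a form of the Nahm transform. In Section~\ref{sec:kernel} we construct a projectively hyperholomorphic bundle $\cU$ on a product $K\times K'$ of generalized Kummer varieties. The construction is modelled on~\cite{Mar24}, and is close to the subject of~\cite{DWZ}. We give full proofs because, in order to reach all polarizations, we use kernels which need not define equivalences. In Section~\ref{sec:k3} we choose a $K3$ surface $S\subset K'$ fixed by an involution (such fixed loci are studied in~\cite{KMO,Flo}), and a compact moduli space of stable bundles on $S$. The classes on $S$ orthogonal to $H^2(K')$ form a lattice of large rank, and this gives enough freedom to obtain every $m$. In Section~\ref{sec:component} we show that $\cU$ transforms this moduli space into a component of a moduli space on $K$. In Section~\ref{sec:main} we move the component along twistor families, which proves Theorem~\ref{thm:kummer}. There we also prove Theorem~\ref{thm:many}, by taking tensor products of bundles with independent holonomy groups.

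\section{Projectively hyperholomorphic bundles}\label{sec:hyper}
\subsection{Invariant classes}
Stability always means slope stability. Let $X$ be a HK manifold. A rational class is invariant if and only if it is killed by the subalgebra $\mathfrak{so}(H^2(X;\RR))\cong\bigwedge^2H^2(X;\RR)$ of the Looijenga--Lunts--Verbitsky algebra~\cite{LL,Ver96b}. A K\"ahler class $\omega$ determines a hyperk\"ahler metric, and hence an action of $SU(2)$ on forms and on cohomology. Its Lie algebra is $\bigwedge^2(\Pi\oplus\RR\omega)$, where $\Pi=(H^{2,0}\oplus H^{0,2})_{\RR}$.

\begin{rmk}\label{rmk:open}
A rational class which is $SU(2)$-invariant for all $\omega$ in a non empty open subset of the K\"ahler cone is invariant. Indeed the above Lie algebras span $\bigwedge^2\Pi\oplus(\Pi\wedge H^{1,1}_{\RR})$, which generates $\bigwedge^2H^2(X;\RR)$. Note also that an invariant class in $H^2$ is zero.
\end{rmk}

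\subsection{Twistor families}
For a holomorphic $\PP^{r-1}$-bundle $\cP$, let $End^0\cP$ be the adjoint vector bundle and let $\Delta(\cP)=c_2(End^0\cP)$. If $P$ is a smooth $PU(r)$-bundle on $X$, we let $M_P(X,\omega)$ be the moduli space of stable projective bundles with underlying smooth bundle $P$. By the Kobayashi--Hitchin correspondence it is homeomorphic to the space of gauge classes of irreducible Hermite--Einstein (HE) connections on $P$.

We use the following results of Verbitsky~\cite[Theorems~2.5, 6.3 and Sections~8, 11]{Ver96a}. They hold on any compact manifold with a hyperk\"ahler metric, for instance on a product of HK manifolds.
\begin{enumerate}
\item[(V1)] If the discriminant of a stable projective bundle is $SU(2)$-invariant, then so is the curvature of its HE connection. Conversely, a connection with $SU(2)$-invariant curvature is integrable and HE for every complex structure of the twistor family.
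\item[(V2)] For such a connection, $h^1(End^0\cP)$ is the same for all these complex structures.
\item[(V3)] On the smooth locus of the moduli space, the resulting complex structures form the twistor family of a hyperk\"ahler metric.
\end{enumerate}

\begin{rmk}\label{rmk:lift}
Let $E$ be a smooth complex vector bundle on $X$ with $c_1(E)\in\NS(X)$. A HE connection on $\PP(E)$ lifts to a HE connection on $E$, uniquely up to gauge because $X$ is simply connected. Since $H^1(\cO_X)=0$ and obstructions are traceless, the two deformation spaces agree. Thus $M_{\PP(E)}(X,\omega)$ is a union of connected components of $M_w(X,\omega)$, where $w$ is the mock Mukai vector of $E$.
\end{rmk}

We call a K\"ahler class \emph{very general} if it is orthogonal to no non zero element of $\NS(X)$. The next argument is used also in~\cite{OG26}.

\begin{prp}\label{prp:transport}
Let $\gamma\colon H^2(X_0;\ZZ)\to H^2(X;\ZZ)$ be a parallel transport operator, and let $\omega_0,\omega$ be very general K\"ahler classes on $X_0,X$. One can identify the underlying smooth manifolds by a deformation inducing $\gamma$, so that for every $P$ with invariant discriminant there is a homeomorphism
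\[
M_P(X_0,\omega_0)\lra M_P(X,\omega).
\]
It maps each smooth compact connected component to a smooth component which is K\"ahler and deformation equivalent to it.
\end{prp}
\begin{proof}
The twistor family of a very general class has members with $\NS=0$. Two such marked manifolds in the same component of the moduli space are joined by a chain of twistor families with $\NS=0$ at all junctions, see~\cite{Ver96b} and~\cite[Section~5]{Mar24}. Thus $\gamma$ is induced by such a chain which starts with the family of $\omega_0$ and ends with the family of $\omega$. At a junction, stability does not depend on the K\"ahler class. So it suffices to consider one twistor family.

By (V1), all moduli spaces in that family are homeomorphic to the space of irreducible connections with $SU(2)$-invariant curvature. The homeomorphisms preserve local dimensions and, by (V2), the dimensions of Zariski tangent spaces. Hence they preserve smoothness. Now apply (V3).
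\end{proof}

\subsection{Holonomy}
\begin{lmm}\label{lmm:holonomy}
Let $H\subset PU(r)$ be the holonomy group of the HE connection of a stable projective bundle on a HK manifold, possibly a $K3$ surface. Then $H=\prod H_j$, where the $H_j$ are compact simple groups of adjoint type, and $\CC^r$ is a tensor product of non trivial irreducible projective representations of the $H_j$.
\end{lmm}
\begin{proof}
The group $H$ is connected because the base is simply connected. Its Lie algebra lies in $\mathfrak{su}(r)$ and acts irreducibly on $\CC^r$. By Schur's Lemma it is semisimple, and $H$ has trivial centre. The lemma follows.
\end{proof}

\subsection{Direct images}
The following is the standard argument for the Nahm transform, see~\cite[Section~3.2]{DK} and~\cite{BBH}. Curvature forms are normalized so that their traces represent $c_1$.

\begin{prp}\label{prp:nahm}
Let $X$ be a HK manifold and $S$ a $K3$ surface, both with a hyperk\"ahler structure, and let $\pi\colon X\times S\to X$ be the projection. Let $\cW$ be a hermitian holomorphic bundle on $X\times S$ with curvature $\Theta+\pi^{*}\lambda\cdot\Id$, where $\Theta$ is invariant for the diagonal $SU(2)$ and $\lambda$ is a real harmonic $(1,1)$-form. Suppose that $H^0(S,\cW_x)=0$ for all $x\in X$. Then $R\pi_{*}\cW=\cF[-1]$, where $\cF$ is a polystable vector bundle. For every non zero direct summand $\cF'$ of $\cF$, the classes $c_1(\cF')/\rk(\cF')-[\lambda]$ and $\Delta(\cF')$ are $SU(2)$-invariant.
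\end{prp}
\begin{proof}
Let $B\subset X$ be a small ball. Multiplying the metric of $\cW$ by a function on $B$, we may remove the term $\lambda$ over $B$. Then the connection makes $\cW$ holomorphic on $(B,J)\times(S,J)$ for every complex structure $J$ of the twistor family.

Each $\cW_x$ is HE of degree $0$, so holomorphic sections of $\cW_x$ and of its dual are parallel. By hypothesis there are none. Thus $H^0(\cW_x)=H^2(\cW_x)=0$ for every $J$, and $R^1\pi_{*}\cW$ is the bundle of fibrewise harmonic $\cW$-valued $(0,1)$-forms. The Chern connection of its $L^2$ metric is covariant differentiation along $B$ followed by harmonic projection.

For every $J$ there is a parallel isometry between $\Lambda^{0,1}_J$ and the bundle of negative spinors on $S$. It identifies harmonic forms with the kernel of the Dirac operator of $\cW_x$. Hence the hermitian bundle $R^1\pi_{*}\cW$ and its connection do not depend on $J$. The curvature is then of type $(1,1)$ for all $J$, that is, $SU(2)$-invariant.

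Undoing the rescaling, we find that the curvature of the $L^2$ metric on $\cF$ is the sum of an $SU(2)$-invariant form and $\lambda\cdot\Id$. This metric is HE, so $\cF$ is polystable and its direct summands are parallel. The last assertion follows by Chern--Weil theory.
\end{proof}

\section{A kernel on a product of generalized Kummer varieties}\label{sec:kernel}
\subsection{Main result}
Let $n\ge2$, and let $G$ be the group of permutations of $\{0,\ldots,n\}$. For an abelian surface $A$, let $N\subset A^{n+1}$ and $K\subset A^{[n+1]}$ be the zero fibres of the summation maps. Let $I\subset K\times N$ be the isospectral variety, with projections
\[
\rho\colon I\to K,\qquad \tau\colon I\to N.
\]
The map $\rho$ is finite and flat of degree $|G|$. The functors $R\tau_{*}\rho^{*}$ and $(\rho_{*}L\tau^{*}(-))^G$ are equivalences between $D^b(K)$ and $D^b_G(N)$, see~\cite{BKR,Hai,Kru,Mea}. We have
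\[
H^2(K;\ZZ)=\mu(H^2(A;\ZZ))\oplus\ZZ\delta,\qquad q_K(\mu(\alpha))=\alpha^2,\quad q_K(\delta)=-2(n+1),
\]
where the sum is orthogonal and $2\delta$ is the class of the exceptional divisor. The group $A[n+1]$ acts compatibly on $N$, $I$ and $K$ by translations. For a second abelian surface $A'$ we write $N',K',\rho',\tau',\delta'$.

\begin{ass}\label{ass:data}
We fix $m\ge1$, a prime $p>\max(2m,4n^2)$, and $\ell\in\{p,4p\}$. We assume that $\NS(A)=\ZZ D$, where $D$ is ample, $D^2=2d$, and $d/\gcd(d,\ell)$ is prime to $\ell$. We set
\[
\nu=D/\ell,\qquad \lambda=\mu(\nu)-\delta/2.
\]
\end{ass}

The \emph{order} of a rational class is its order modulo integral classes.

\begin{prp}\label{prp:kernel}
There exist an abelian surface $A'$, a subgroup $\Gamma\subset A'[n+1]$ and a vector bundle $\cU$ on $K\times K'$ with the following properties.
\begin{enumerate}
\item We have $c_1(\cU)/\rk(\cU)=\lambda+\lambda'$, where $\lambda'=\mu(\nu')-\delta'/2$ and $\nu'\in\NS(A')_{\QQ}$ has order $\ell$.
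\item There are a Hodge isometry $\phi\colon H^2(K;\QQ)\to H^2(K';\QQ)$ and a non empty open set $\Omega$ of K\"ahler classes on $K$ such that the following holds for $\omega\in\Omega$. The class $\phi(\omega)$ is K\"ahler, and $\cU$ is stable for $\omega+\phi(\omega)$. If the hyperk\"ahler structures of $K$ and $K'$ are matched by $\phi$, the traceless part of the HE curvature of $\cU$ is $SU(2)$-invariant.
\item Let $\Phi\colon D^b(K')\to D^b(K)$ be the functor with kernel $\cU$. For $g\in\Gamma$ there are isomorphisms $(\Id\times g)^{*}\cU\cong\cU$. For all $B,B'\in D^b(K')$ and all $j$ they induce an isomorphism
\[
\bigoplus_{g\in\Gamma}\Ext^j(B,g^{*}B')\overset{\sim}{\lra}\Ext^j(\Phi(B),\Phi(B')).
\]
\item If $n=3$ and $\ell=4p$, then $\Gamma$ does not contain $A'[2]$.
\end{enumerate}
\end{prp}

\subsection{Semi-homogeneous bundles}
We recall some results of Mukai~\cite[Sections~5--7]{Muk78}. Let $E$ be a simple semi-homogeneous bundle on an abelian variety $\Lambda_{\RR}/\Lambda$, and view $\theta=c_1(E)/\rk(E)$ as an alternating form on $\Lambda_{\RR}$. The pull-back of $E$ by some isogeny is a sum of copies of a line bundle. In particular $\ch(E)=\rk(E)e^{\theta}$ and $E$ is stable. Moreover
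\begin{equation}\label{eq:graph}
\{(a,\xi)\mid t_a^{*}E\cong E\otimes\xi\}\ \text{ is the image of }\ \{(z,\theta(z,\cdot))\mid z\in\Lambda_{\RR}\}
\end{equation}
in the product of the abelian variety and its dual. Lastly $End\,E=\bigoplus_{\xi\in\Sigma(E)}\xi$, where $\Sigma(E)=\{\xi\mid E\otimes\xi\cong E\}$. By~\eqref{eq:graph}, the exponent of $\Sigma(E)$ is the order of $\theta$.

The Mukai vector $(\ell^2,\ell D,d)/\gcd(d,\ell)$ is isotropic, and its first and last entries are coprime. So the corresponding moduli space is an abelian surface $A'$ isogenous to $A$, and there is a universal bundle $\cE$ on $A\times A'$. It is semi-homogeneous and is the kernel of an equivalence, see~\cite{Orl,Yos}. Write
\[
\ch(\cE)=r_0\exp(\nu+\nu'+\pi_0),\qquad \nu'\in\NS(A')_{\QQ},\quad \pi_0\in H^1(A;\QQ)\otimes H^1(A';\QQ).
\]
The correspondence $r_0e^{\pi_0}$ preserves the Mukai pairing. Therefore
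\[
\psi_0:=r_0\pi_0^2/2\in H^2(A;\QQ)\otimes H^2(A';\QQ)
\]
defines a Hodge isometry $H^2(A;\QQ)\to H^2(A';\QQ)$. The restrictions of $\cE$ to the fibres of both projections are simple, so $\Sigma:=\Sigma(\cE)$ maps isomorphically to their groups $\Sigma$. It follows that $\nu'$ has order $\ell$.

Let $\wt{\cV}$ be the restriction of $\cE^{\boxtimes(n+1)}$ to $N\times N'$, linearized for the diagonal action of $G$ by permuting the factors.

\begin{lmm}\label{lmm:semihom}
There is a $G$-invariant direct summand $\cV\subset\wt{\cV}$ such that:
\begin{enumerate}
\item[(a)] the restrictions $\cV_x$, $\cV_y$ to the fibres of both projections are simple and semi-homogeneous;
\item[(b)] a transposition acts with trace $\rk(\cV)/r_0$ on the fibre at each of its fixed points;
\item[(c)] for some subgroup $\Gamma\subset A'[n+1]\subset N'$, we have $\cV_y\cong\cV_{y'}$ if and only if $y'-y\in\Gamma$, and $(\Id\times t_g)^{*}\cV\cong\cV$ equivariantly for $g\in\Gamma$;
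\item[(d)] the functor $\Phi_{\cV}\colon D^b(N')\to D^b(N)$ and its right adjoint satisfy $\bigoplus_{g\in\Gamma}t_g^{*}\cong\Phi_{\cV}^R\Phi_{\cV}$, via the map defined by {\rm(c)}.
\end{enumerate}
\end{lmm}
\begin{proof}
If $\xi_0,\ldots,\xi_n\in\wh{A}$, then $\xi_0\boxtimes\cdots\boxtimes\xi_n$ is trivial on $N$ if and only if all the $\xi_i$ are equal. The bundle $End\,\wt{\cV}$ is the sum of the line bundles $\xi_0\boxtimes\cdots\boxtimes\xi_n$ with $\xi_i\in\Sigma$. Such a summand is trivial on $N\times N'$, or on a fibre of either projection, exactly when all the $\xi_i$ are equal. So the algebra $\mathfrak A=H^0(End\,\wt{\cV})$ restricts isomorphically to the endomorphism algebra on each of these fibres.

Evaluation at the origin identifies $\mathfrak A$ with the span of the operators $u_\xi^{\otimes(n+1)}$, where $u_\xi$ spans the fibre of $\xi\subset End\,\cE$ and $u_0=\Id$. In particular $\mathfrak A$ commutes with $G$. The algebra is semisimple because $\wt{\cV}$ is polystable. Let $e=\sum a_\xi u_\xi^{\otimes(n+1)}$ be a primitive idempotent and let $\cV=e\wt{\cV}$. Then (a) holds.

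For $\xi\ne0$ we have $\tr u_\xi=0$. If $\sigma$ is a transposition, then $\tr(\sigma u^{\otimes(n+1)})=\tr(u^2)\tr(u)^{n-1}$. As $n\ge2$, we get $\tr e=a_0r_0^{n+1}$ and $\tr(\sigma e)=a_0r_0^n$. The fixed locus of $\sigma$ is isomorphic to $(A\times A')^{n-1}$, hence connected, and (b) follows.

Let $f\colon\wh{A}\to A'$ be the isogeny such that $\cE_y\otimes\xi\cong\cE_{y+f(\xi)}$. Then $Hom(\wt{\cV}_y,\wt{\cV}_{y'})$ is a sum of line bundles $\boxtimes\,\xi_i$ with $f(\xi_i)=y'_i-y_i$. If one of them is trivial, all the $y_i'-y_i$ are equal to one element $g$, and $g\in A'[n+1]$. For any such $g$ we have $(\Id\times t_g)^{*}\cE\cong\cE\otimes\zeta$ with $\zeta$ algebraically trivial. The bundle $\zeta^{\boxtimes(n+1)}$ is equivariantly trivial on $N\times N'$, so $(\Id\times t_g)^{*}\wt{\cV}\cong\wt{\cV}$ equivariantly. Thus $\Hom(\cV,(\Id\times t_g)^{*}\cV)$ is a direct summand of $\mathfrak A$. It consists of equivariant maps and restricts isomorphically to $\Hom(\cV_y,\cV_{y+g})$ for every $y$. By stability its non zero elements are isomorphisms. This proves (c).

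The map in (d) comes from a map of kernels, so it suffices to test it on skyscraper sheaves $\cO_y$. By the previous paragraph, $\Phi^R_{\cV}(\cV_y)$ is supported on $y+\Gamma$, and it is $\Gamma$-invariant. For $(\xi_i)$ near $0$ with $\sum\xi_i=0$ we have $\cV_{y+(f(\xi_i))}\cong\cV_y\otimes(\boxtimes\,\xi_i)$, because a family of direct summands of $\wt{\cV}_y$ is locally constant. This identifies the germ of $N'$ at $y$ with the germ of $\wh{N}$ at $0$. The trivial bundle occurs exactly once in $End\,\cV_y$. Hence Mukai's computation of the cohomology of the Poincar\'e bundle~\cite{Muk81} gives $\Phi_{\cV}^R(\cV_y)\cong\bigoplus_{g\in\Gamma}\cO_{y+g}$. Each component of our map is adjoint to an isomorphism, so it is non zero. This proves (d).
\end{proof}

We allow the linearization of $\cV$ to be multiplied by the sign character; the choice will be made in Subsection~\ref{subsec:proofkernel}. The trace in (b) is then $t\rk(\cV)$, where $t=\pm1/r_0$. We define the vector bundle
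\begin{equation}\label{eq:U}
\cU:=\bigl((\rho\times\rho')_{*}(\tau\times\tau')^{*}\cV\bigr)^G.
\end{equation}
If $y\in N'$ has distinct coordinates, the restriction of $\cU$ to the corresponding copy of $K$ is $\cU_y=\rho_{*}\tau^{*}\cV_y$. The same holds with the two factors exchanged.

\subsection{The discriminant of $\cU$}
For a vector bundle $\cF$ let $\Var(\cF)=-\Delta(\cF)/\rk(\cF)^2$. This is the variance of the Chern roots, that is, the mean of their squares minus the square of their mean.

\begin{lmm}\label{lmm:fibre}
We have $c_1(\cU_y)/\rk(\cU)=\lambda$ and $\Var(\cU_y)=-c_2(K)/12$.
\end{lmm}
\begin{proof}
The non curvilinear subschemes form a subset of codimension $4$ in $K$. So we may compute after pulling back to the preimage $I^c\subset I$ of the curvilinear locus. Locally a curvilinear scheme has equations $P(z)=0$, $z'=Q(z)$, and $I^c$ parametrizes orderings of the roots of $P$. Hence $I^c$ is smooth, and the scheme $\{x_i=x_j\}$ is a smooth divisor $E_{ij}$, with local equation $z_i=z_j$. Let $e_{ij}$ be its class. Then $\rho^{*}\delta=\sum_{i<j}e_{ij}$, and $e_{ij}e_{ik}=e_{ij}e_{jk}=e_{ik}e_{jk}$ for $i<j<k$. Put
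\[
\mathsf A=\sum_{i<j}e_{ij}^2,\qquad \mathsf B=\sum_{i<j<k}e_{ij}e_{jk}.
\]

The scheme $I^c\times_KI^c$ is the union of the graphs of the elements of $G$, which we view as orderings of $\{0,\ldots,n\}$ and list lexicographically. Iterated Newton interpolation filters its structure sheaf, with quotients the line bundles $\cO(-\sum_{i<j}\epsilon_{ij}(\sigma)E_{ij})$ on the graphs. Here $\epsilon_{ij}(\sigma)$ is $1$ if $j$ precedes $i$ in $\sigma$, and $0$ otherwise. Thus the Chern roots of $\rho^{*}\cU_y$ are the classes
\[
\rho^{*}\mu(\nu)-\sum_{i<j}\epsilon_{ij}(\sigma)e_{ij},\qquad\sigma\in G,
\]
each with multiplicity $\rk(\cV)$. The function $\epsilon_{ij}$ has mean $1/2$ and variance $1/4$. Disjoint pairs of indices give independent functions. For $i<j<k$, the covariances of $(\epsilon_{ij},\epsilon_{ik})$, $(\epsilon_{ik},\epsilon_{jk})$ and $(\epsilon_{ij},\epsilon_{jk})$ are $1/12$, $1/12$ and $-1/12$. This gives the formula for $c_1$, and
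\begin{equation}\label{eq:var}
\rho^{*}\Var(\cU_y)=\mathsf A/4+\mathsf B/6.
\end{equation}

Let $Z$ be the universal subscheme. Up to trivial summands, the $K$-theory class of the tangent bundle is $\chi(\cO,\cO_Z)+\chi(\cO_Z,\cO)-\chi(\cO_Z,\cO_Z)$, where $\chi$ is the alternating sum of relative Ext sheaves~\cite[Proposition~2.2]{EGL}. Over $I^c$ the sheaf $\cO_Z$ has a filtration with quotients $\cO_{x_j}\otimes L_j$, where $c_1(L_j)=-\sum_{i<j}e_{ij}$. So the first two terms contribute $\sum_jc_1(L_j)^2=\mathsf A+2\mathsf B$ to $\ch_2$. The Chern character of $\chi(\cO_{x_i},\cO_{x_j})$ is the pull-back of the class of the diagonal of $A^2$. It is zero for $i=j$, and it is $-e_{ij}^2$ for $i\ne j$ by the excess intersection formula. So the third term contributes $2\mathsf A$. We get $-\rho^{*}c_2(K)=3\mathsf A+2\mathsf B$, and we conclude by~\eqref{eq:var}.
\end{proof}

\begin{lmm}\label{lmm:mixed}
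The component of $\Var(\cU)$ in $H^2(K)\otimes H^2(K')$ is $\frac{2}{nr_0}\psi$, where
\[
\psi=(\mu\otimes\mu)(\psi_0)+\frac{tr_0}{2(n+1)}\,\delta\otimes\delta'.
\]
\end{lmm}
\begin{proof}
Let $N^0\subset N$ be the set of points with distinct coordinates, and let $C\subset K$ be a general non trivial fibre of the Hilbert--Chow map. Pull-back to $N^0$ kills $\delta$ and is injective on the image of $\mu$. Restriction to $C$ kills the image of $\mu$, and $\delta\cdot C=-1$. So it suffices to compute on the four products of $N^0$ or $C$ with $N'^0$ or $C'$.

On $N^0\times N'^0$ the pull-back of $\cU$ is $\bigoplus_{\sigma\in G}(\Id\times\sigma)^{*}\cV$. Write $H^1(N;\RR)=H^1(A;\RR)\otimes\RR^n$, where $\RR^n$ is the standard representation of $G$ with an orthonormal basis, and do the same for $N'$. Up to a common summand, the Chern roots are $\pi_\sigma=\sum_{j,k}\sigma_{jk}\pi_0^{(j,k)}$. Here $(\sigma_{jk})$ is the matrix of $\sigma$, and the superscript refers to the $j$-th copy of $H^1(A)$ and the $k$-th copy of $H^1(A')$. By Schur's orthogonality relations, $\pi_\sigma$ has mean zero and $\pi_\sigma^2$ has mean
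\[
\frac1n\sum_{j,k}(\pi_0^2)^{(j,k)}=\frac{2}{nr_0}(\mu\otimes\mu)(\psi_0).
\]

On $N^0\times C'$ the Chern roots are $\mu(\nu)$ and $\mu(\nu)-\delta'$, so there is no mixed term. The same holds on $C\times N'^0$.

The scheme $\rho^{-1}(C)$ is a disjoint union of double curves. Each has a transposition as its stabilizer, and its structure sheaf has eigensheaves $\cO_C$ and $\cO_C(-\delta)$, with eigenvalues $1$ and $-1$. Thus $\cU_{|C\times C'}$ is a direct sum indexed by the $G$-orbits of pairs of double curves, with ranks proportional to the sizes of the orbits. In each summand the Chern roots have mean $-(\delta+\delta')/2$, and they differ from it by $\pm(\delta+\delta')/2$ or by $\pm(\delta-\delta')/2$. If the two stabilizers differ, the two kinds are equally frequent. If they agree, the frequencies are $(1+t)/2$ and $(1-t)/2$. The latter case accounts for the fraction $\binom{n+1}{2}^{-1}$ of the rank. Hence the mixed term is $\frac{t}{n(n+1)}\delta\otimes\delta'$, as required.
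\end{proof}

\subsection{Proof of Proposition~\ref{prp:kernel}}\label{subsec:proofkernel}
Item (1) follows from Lemma~\ref{lmm:fibre}, applied to both factors.

(2): The class $\psi$ defines a Hodge isometry, which maps $\mu(\alpha)$ to $\mu(\psi_0(\alpha))$ and $\delta$ to $-tr_0\delta'$. Choose $\varepsilon=\pm1$ such that $D'=\varepsilon\psi_0(D)$ is ample, and put $\phi=\varepsilon\psi$. Choose the linearization of $\cV$ so that $\phi(\delta)=\delta'$.

Let $y\in N'$ be general. The pull-back of $\cU_y$ to $N^0$ is $\bigoplus_\sigma\cV_{\sigma y}$. The summands are stable, pairwise non isomorphic and of equal slope, and $G$ permutes them transitively. Hence a $G$-invariant subsheaf of intermediate rank has smaller slope. Therefore, if $\cH\subset\cU_y$ has intermediate rank, the integral class $\xi=\rk(\cU_y)c_1(\cH)-\rk(\cH)c_1(\cU_y)$ satisfies $q_K(\xi,\mu(D))\le-1$. For a fixed ample class $H$, the numbers $q_K(\xi,H)$ are bounded above. So $\cU_y$ is stable for $\mu(D)+\epsilon H$, or equivalently for $\mu(D)-\epsilon\delta$, for all small $\epsilon>0$. Likewise a general $\cU_x$ is stable for $\mu(D')-\epsilon\delta'$.

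Let $\Omega$ be a small neighbourhood of $\mu(D)-\epsilon\delta$ in the K\"ahler cone. Stability is open in families and depends only on the projection of the K\"ahler class to $\NS_{\RR}$. So for $\omega\in\Omega$ the restrictions of $\cU$ to general fibres of both projections are stable. The degree of a sheaf on $K\times K'$ is a positive combination of its degrees on these fibres, hence $\cU$ is stable. By Lemmas~\ref{lmm:fibre} and~\ref{lmm:mixed},
\[
\frac{\Delta(\cU)}{\rk(\cU)^2}=\frac{c_2(K)+c_2(K')}{12}-\frac{2}{nr_0}\psi .
\]
If $\phi$ matches the two triples of K\"ahler classes, then it is $SU(2)$-equivariant, and this class is $SU(2)$-invariant. Now apply (V1).

(3): By~\eqref{eq:U}, $\Phi$ is the composition of $R\tau'_{*}\rho'^{*}$, the equivariant functor $\Phi_{\cV}$, and $(\rho_{*}L\tau^{*}(-))^G$. The first and last functors are equivalences, and the first commutes with $\Gamma$. So the assertion follows from Lemma~\ref{lmm:semihom}(c),(d) by taking $G$-invariants.

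(4): Let $\Lambda=H_1(A';\ZZ)$. Since $\nu'$ has order $4p$, the homomorphism $2p\nu'(u,\cdot)\colon\Lambda\to\QQ/\ZZ$ depends only on the class of $u\in\Lambda$ modulo $2\Lambda$, and it is non zero for some $u$. Suppose that $g=u/2\in A'[2]$ lies in $\Gamma$. By~\eqref{eq:graph} applied to $\cV_x$, there are lifts $z_0,\ldots,z_3\in\Lambda_{\RR}$ of $g$ with $\sum z_i=0$ and $\nu'(z_i-z_j,\Lambda)\subset\ZZ$. Summing over $j$ gives $2\nu'(2z_0,\Lambda)\subset\ZZ$. Since $2z_0\equiv u\pmod{2\Lambda}$, this is a contradiction. \qed

\section{Stable bundles on a $K3$ surface in $K'$}\label{sec:k3}
\subsection{The surface}
\begin{prp}\label{prp:surface}
There is a $K3$ surface $i\colon S\hookrightarrow K'$, with normal bundle $\cN$, such that:
\begin{enumerate}
\item $S$ is a hyperk\"ahler submanifold for every K\"ahler class on $K'$, and $(i^{*}\alpha)^2=2q_{K'}(\alpha)$ for all $\alpha\in H^2(K')$;
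\item the stabilizer $\Gamma_S\subset\Gamma$ of $S$ is trivial, except that it may have order $2$ if $(n,\ell)=(3,p)$, and $S\cap gS$ is finite for $g\in\Gamma\setminus\Gamma_S$;
\item $H^0(S,\cN)=0$.
\end{enumerate}
\end{prp}
\begin{proof}
By Gauss' theorem on triangular numbers, $n-2=\sum_{j=1}^3k_j(k_j+1)/2$ with $k_j\ge0$. Put $k_0=1$ and choose affinely independent points $a_0,\ldots,a_3\in A'[2]$. Let $Z_0\subset A'$ be the scheme of length $n-1$ with ideal $\prod\gm_{a_j}^{k_j}$. If $n=3$, then $Z_0$ consists of two reduced points. If moreover $\ell=4p$, we choose them with difference outside $\Gamma$, by Proposition~\ref{prp:kernel}(4).

Let $S\subset A'^{[n+1]}$ be the closure of the set of schemes $Z_0\sqcup\{x,-x\}$ with $x\notin A'[2]$. By a dimension count, the tangent space to the Hilbert scheme at the ideal $\gm^k$ is
\begin{equation}\label{eq:fat}
\Hom(\gm^k/\gm^{k+1},\gm^{k-1}/\gm^k),
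\end{equation}
and $-1_{A'}$ acts on it as $-1$. So $S$ is a component of the fixed locus of $-1_{A'}$. It is smooth, symplectic and birational to $A'/\pm1$, hence it is the Kummer $K3$ surface of $A'$. It lies in a fibre of the summation map, which we identify with $K'$ by a translation.

(1): The involution acts trivially on $H^2(K')$, so it preserves every hyperk\"ahler structure. Thus $S$ is a totally geodesic hyperk\"ahler submanifold. Its class is invariant by Remark~\ref{rmk:open}, so $(i^{*}\alpha)^2$ is a multiple of $q_{K'}(\alpha)$. The factor is $2$, because the double cover $A'\dashrightarrow S$ pulls $i^{*}\mu(\beta)$ back to $2\beta$.

(2): A translation preserving $S$ preserves the cycle of $Z_0$. If it is non trivial, it has order $2$ and acts freely on the support. By affine independence, the support then consists of two points of equal multiplicity, and so $n=3$. The statement on $\Gamma_S$ follows. If $S\cap gS$ contains a curve, the tangent spaces of $S$ and $gS$ at a point of it are the same quaternionic line. Then $S=gS$, as both are totally geodesic.

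(3): The bundle $\cN$ is a direct summand of the restriction of the tangent bundle of $K'$. So it suffices to show that every vector field on $A'^{[n+1]}$ along $S$ is an infinitesimal translation, since non zero translations are not tangent to $K'$.

Over $A'\setminus A'[2]$ the tangent bundle of $A'^{[n+1]}$ pulls back to the trivial bundle with fibre $T_0A'\oplus T_0A'\oplus T_{Z_0}$. By Hartogs' theorem our field is constant there. Its first two components agree because it descends to $S$. After subtracting a translation we may assume that it is $(0,0,\varphi)$.

Consider a point at which $Z_0$ has ideal $\gm^k$ with $k\ge1$. By~\eqref{eq:fat}, $\varphi$ maps binary forms of degree $k$ to forms of degree $k-1$. Let $(y,z)$ be any linear coordinates centred at the point. The ideals
\[
\mathfrak a_u=\bigl(y\,\gm^{k-1},\ z^k(z^2-u^2)\bigr),\qquad |u|\ll1,
\]
define an arc in $S$. For all $u$, the monomials of degree less than $k$ together with $z^k,z^{k+1}$ form a basis of $\cO/\mathfrak a_u$. Let $F$ be a form of degree $k$ divisible by $y$, and let $b$ be the coefficient of $z^{k-1}$ in $\varphi(F)$. For $u\ne0$ our field, viewed in $\Hom(\mathfrak a_u,\cO/\mathfrak a_u)$, maps $F$ to the function which equals $\varphi(F)$ on $Z_0$ and vanishes at $(0,\pm u)$. That function is
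\[
\varphi(F)-b\,u^{-2}z^{k+1}.
\]
Regularity at $u=0$ forces $b=0$. Thus every linear factor of a form $F$ divides $\varphi(F)$. Taking $F$ with $k$ distinct factors, we get $\varphi=0$.
\end{proof}

\subsection{The moduli space}
Let $T\subset H^2(S;\ZZ)$ be the orthogonal complement of $i^{*}H^2(K')$. It is orthogonal to the three K\"ahler classes of a hyperk\"ahler structure, so it is negative definite and contained in $\NS(S)$. Since $b_2(K')=7$, the rank of $T$ is at least $15$ and its discriminant group has at most $7$ generators.

\begin{prp}\label{prp:moduli}
Let $\omega\in\Omega$ be very general, and let $m'=m|\Gamma_S|$. There is a $\Gamma_S$-invariant Mukai vector $v=(R,c,s)$ on $S$, with $c/R+i^{*}\lambda'\in T_{\QQ}$, such that:
\begin{enumerate}
\item the moduli space $\cM$ of $i^{*}\phi(\omega)$ stable vector bundles with Mukai vector $v$ is a HK manifold of type $K3^{[m']}$;
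\item $H^0(S,End\,V\otimes\cN)=0$ for all $[V]\in\cM$;
\item $H^0(S,i^{*}\cU_x\otimes V)=0$ for all $[V]\in\cM$ and all $x\in K$.
\end{enumerate}
\end{prp}
\begin{proof}
Let $R$ be the least positive integer for which there exists $c_0\in H^2(S;\ZZ)$ with $c_0+R\,i^{*}\lambda'\in T_{\QQ}$. Note that $c_0\in\NS(S)$. Intersecting with $i^{*}\mu(\beta)$ gives $2R\,\nu'\cdot\beta\in\ZZ$ for all integral $\beta$. Hence $p$ divides $R$.

We look for a $\Gamma_S$-invariant $c\in c_0+T$ with
\begin{equation}\label{eq:cong}
c^2/2\equiv m'-1\pmod R.
\end{equation}
Suppose first that $\Gamma_S$ is trivial. For each prime $p'$, the lattice $T\otimes\ZZ_{p'}$ has an even unimodular summand of rank at least $8$, so it contains a hyperbolic plane. This plane splits off $H^2(S;\ZZ_{p'})$. By changing the component of $c_0$ in it, we can give $c^2/2$ any value in $\ZZ_{p'}$. The Chinese Remainder Theorem now gives~\eqref{eq:cong}.

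Suppose next that $\Gamma_S=\{0,g\}$, so that $n=3$ and $\ell=p$. Let $E_a\subset S$ be the exceptional curve over $a\in A'[2]$. If $a\notin Z_0$, then $E_a$ is a fibre of the Hilbert--Chow map and $i^{*}\delta'\cdot E_a=-1$. These curves give seven $g$-invariant classes $F_1,\ldots,F_7$ of the form $E_a+E_{a+g}$. Since $(i^{*}\delta')^2=-16$, we have $R=p$ and we may take
\[
c_0=-i^{*}\mu(p\nu')+4pF_1 .
\]
The differences $F_j-F_k$ span a $g$-invariant sublattice of $T$ of rank $6$ and discriminant $7\cdot4^6$. Since $p>7$, it contains a hyperbolic plane over $\ZZ_p$. We get~\eqref{eq:cong} as before.

By~\eqref{eq:cong} there is $s\in\ZZ$ with $v^2=c^2-2Rs=2m'-2$. The pair $(R,c)$ is primitive, by minimality of $R$.

(1): Since $\phi(\omega)$ is very general, a class in $\NS(S)$ orthogonal to $i^{*}\phi(\omega)$ lies in $T$. If $Rc'-R'c\in T$ with $c'$ integral, then $c'+R'i^{*}\lambda'\in T_{\QQ}$, which is impossible for $0<R'<R$. Hence $i^{*}\phi(\omega)$ lies on none of the walls defined by such classes, and there are no strictly semistable sheaves. As the walls are locally finite, a nearby $v$-generic polarization has the same stable sheaves. Their moduli space is a HK variety of type $K3^{[m']}$, see~\cite{Yos} and~\cite[Chapter~6]{HL}. If $V$ is one of them and $V^{\vee\vee}/V$ has length $k$, then
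\[
-2\le v(V^{\vee\vee})^2=2m'-2-2Rk.
\]
Since $R>2m\ge m'$ we get $k=0$. So all these sheaves are locally free.

(2): By Proposition~\ref{prp:surface}(3) it suffices to consider $End^0V\otimes\cN$. This bundle is HE of degree $0$, so a non zero section is parallel. It yields a non zero parallel subbundle $\cN_0\subset End^0V$ of rank at most $2n-2$.

Let $H=\prod H_j$ be the holonomy group of $\PP(V)$. By Lemma~\ref{lmm:holonomy}, $\PP(V)$ is the tensor product of stable projective bundles $\cP_j$ of ranks $R_j\ge2$. Riemann--Roch gives $2R_j^2-\Delta(\cP_j)=2+\chi(End^0\cP_j)\le2$, hence $\Delta(\cP_j)/R_j^2\ge3/2$. On the other hand
\[
\sum_j\frac{\Delta(\cP_j)}{R_j^2}=\frac{\Delta(V)}{R^2}=2+\frac{2m'-2}{R^2}<3.
\]
So $H$ is simple. It acts non trivially, hence faithfully, on the fibre of $\cN_0$. Thus $|\pi_1(H)|\le\dim H<4n^2$. The class of $c$ in $H^2(S;\ZZ/R)=H^2(S;\pi_1(PU(R)))$ has order $R$, and it comes from $H^2(S;\pi_1(H))$. This contradicts $R\ge p>4n^2$.

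(3): The harmonic representative of $\lambda'$ is the sum of a multiple of the K\"ahler form and an $SU(2)$-invariant form. So it restricts to a harmonic form on $S$. By Proposition~\ref{prp:kernel}(2), the induced metric on $i^{*}\cU_x$ is then HE, with the same slope as $V^{\vee}$. A non zero map $V^{\vee}\to i^{*}\cU_x$ identifies $V^{\vee}$ with a parallel subbundle. The curvature of $\cU$ is bounded on $K\times K'$, so this can happen only for $c$ in a finite set, independent of $x$. Let $L$ be a line bundle whose class is a non zero $\Gamma_S$-invariant element of $T$. Multiplying $v$ by $\ch(L^k)$ with $k\gg0$ moves $c$ out of that finite set and preserves all the other properties.
\end{proof}

\section{A component of $M_{w_0}(K,\omega)$ of type $K3^{[m]}$}\label{sec:component}
\subsection{Main result}
\begin{thm}\label{thm:model}
Suppose that Assumption~\ref{ass:data} holds, and let $\omega\in\Omega$ be very general. There is a mock Mukai vector $w_0=(r,r\lambda,s_0)$, with $s_0$ invariant, such that $M_{w_0}(K,\omega)$ has a connected component which is a HK manifold of type $K3^{[m]}$.
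\end{thm}

\subsection{The transformed bundles}
Let $\cM$ be as in Proposition~\ref{prp:moduli}. For $[V]\in\cM$ set
\[
\cF_V:=\Phi(i_{*}V)[1].
\]

\begin{lmm}\label{lmm:polystable}
The object $\cF_V$ is an $\omega$ polystable vector bundle. Each of its non zero direct summands has $c_1/\rk=\lambda$ and invariant discriminant.
\end{lmm}
\begin{proof}
Give $\cW=\cU_{|K\times S}\otimes V$ the product of the HE metrics. The traceless parts of the curvatures of both factors are $SU(2)$-invariant. The scalar part is the sum of the harmonic representatives of $\lambda$ and of $i^{*}\lambda'+c/R$. The latter class lies in $T_{\QQ}$, so its harmonic representative is anti-self-dual, that is, $SU(2)$-invariant. By Proposition~\ref{prp:moduli}(3) we may apply Proposition~\ref{prp:nahm}, and this gives the first assertion.

The bundle $V$ remains stable when $\omega$ varies in a small open set, and $\cF_V$ does not depend on $\omega$. So Proposition~\ref{prp:nahm} applies to all classes in this open set. The second assertion follows from Remark~\ref{rmk:open}.
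\end{proof}

\begin{lmm}\label{lmm:ext}
Let $[V],[V']\in\cM$ be fixed by $\Gamma_S$. Then $\Phi$ induces isomorphisms
\[
\Hom(\cF_V,\cF_{V'})\cong\bigoplus_{g\in\Gamma_S}\Hom(V,g^{*}V'),\qquad
\Ext^1(\cF_V,\cF_V)\cong\bigoplus_{g\in\Gamma_S}\Ext^1_S(V,g^{*}V).
\]
\end{lmm}
\begin{proof}
We apply Proposition~\ref{prp:kernel}(3). If $g\notin\Gamma_S$, the supports of $i_{*}V$ and $g^{*}i_{*}V'$ meet in a finite set, along which the second sheaf has depth $2$. So their $\Hom$ and $\Ext^1$ vanish. If $g\in\Gamma_S$, then $g^{*}V\cong V$, and we use the exact sequence
\[
0\lra\Ext^1_S(V,V)\lra\Ext^1_{K'}(i_{*}V,i_{*}V)\lra H^0(S,End\,V\otimes\cN).
\]
Its last term vanishes by Proposition~\ref{prp:moduli}(2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:model}}
Suppose first that $\Gamma_S$ is trivial. By Lemma~\ref{lmm:ext} each $\cF_V$ is non zero and simple, so it is stable by Lemma~\ref{lmm:polystable}. Applying $\Phi$ to local universal families, we get a holomorphic map
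\[
\cM\lra M_{w_0}(K,\omega),\qquad [V]\mapsto[\cF_V],
\]
with $w_0$ of the required form. Its differential is the map induced by $\Phi$ on $\Ext^1$. By Lemma~\ref{lmm:ext} the map is injective, and it is bijective on Zariski tangent spaces. Since $\cM$ is smooth, it is an open embedding. Since $\cM$ is compact and connected, its image is a connected component.

Now suppose that $\Gamma_S=\{0,g\}$. Then $g$ is a symplectic involution of $S$ which fixes $v$ and $i^{*}\phi(\omega)$. It induces a symplectic involution of $\cM$, which is non trivial because it acts non trivially on $v^{\bot}\cong H^2(\cM)$. As $\cM$ is of type $K3^{[2m]}$, the fixed locus has a component $\cM'$ of type $K3^{[m]}$, by~\cite[Theorem~1.1(i)]{KMO}.

Let $[V]\in\cM'$. An isomorphism $V\cong g^{*}V$, combined with $\Phi\circ g^{*}\cong\Phi$, gives an automorphism $\vartheta$ of $\cF_V$. Since $V$ and $\cU$ are simple, we may normalize it so that $\vartheta^2=1$. By Lemma~\ref{lmm:ext}, the endomorphisms $1$ and $\vartheta$ form a basis of $\Hom(\cF_V,\cF_V)$. So the eigenbundles $\cF_V^{\pm}$ are non zero and simple, hence stable. Because $\cM'$ is simply connected, the sign of $\vartheta$ can be chosen continuously. We get a holomorphic map $[V]\mapsto[\cF^{+}_V]$ on $\cM'$, and it is injective by Lemma~\ref{lmm:ext}.

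Let $\mathfrak t=\Phi(\Ext^1_S(V,V))$. Then $\Ext^1(\cF_V,\cF_V)=\mathfrak t\oplus\vartheta\mathfrak t$. By naturality, conjugation by $\vartheta$ acts on $\mathfrak t$ as the differential of $g$. So the classes commuting with $\vartheta$ form the subspace $\mathfrak t^g\oplus\vartheta\mathfrak t^g$, and
\[
\tfrac12(1+\vartheta)\colon\ T_{[V]}\cM'=\mathfrak t^g\lra\Ext^1(\cF_V^{+},\cF^{+}_V)
\]
is an isomorphism. This is the differential of our map, and we conclude as before. \qed

\section{The main results}\label{sec:main}
\subsection{Choice of the numerical data}
\begin{lmm}\label{lmm:lattice}
Let $X$ be of type $\Kum_n$, let $h\in H^2(X;\ZZ)$ be primitive, and let $p>\max(2m,4n^2)$ be prime. There exist $\ell$ and $(A,D)$ as in Assumption~\ref{ass:data}, and a parallel transport operator $\gamma\colon H^2(K;\ZZ)\to H^2(X;\ZZ)$, such that
\[
\gamma(\lambda)\in\QQ h+H^2(X;\ZZ).
\]
\end{lmm}
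\begin{proof}
Identify $H^2(X;\ZZ)$, by parallel transport, with the lattice $U^{\oplus3}\oplus\ZZ\delta$ of a generalized Kummer variety. Let $e,f$ be a standard basis of one copy of $U$. Let $a$ be the divisibility of $h$, and let $b$ be the coefficient of $\delta$ in $h$. Then $a$ divides $2n+2$ and is prime to $b$, and $h-b\delta$ is divisible by $a$. For any $b'\equiv b\pmod a$, the number
\[
d_0=\frac{q_X(h)+(2n+2)b'^2}{2a^2}
\]
is an integer. The primitive vector $h'=a(e+d_0f)+b'\delta$ has the same square and divisibility as $h$, and $h'/a$ and $h/a$ agree in the discriminant group. By Eichler's criterion~\cite[Proposition~3.3]{GHS}, $h$ is mapped to $h'$ by an orientation preserving isometry of determinant $1$ which acts trivially on the discriminant group. Such isometries are monodromy operators~\cite[Theorem~1.4]{Mar23}. So we may assume that $h=h'$.

If $a$ is odd, let $\ell=4p$. Choose $b'\equiv2p\pmod{4p}$ and $k$ with $ka\equiv1\pmod{4p}$, and put $\kappa=k/4p$. If $a$ is even, let $\ell=p$. Choose $b'$ divisible by $p$ (it is necessarily odd) and an odd $k$ with $ka/2\equiv1\pmod p$, and put $\kappa=k/2p$. In both cases
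\[
\kappa h\equiv\frac{e+d_0f}{\ell}-\frac{\delta}{2}\pmod{H^2(X;\ZZ)}.
\]
Choose a positive $d\equiv d_0\pmod\ell$ such that $d/\gcd(d,\ell)$ is prime to $\ell$. Deform the underlying torus to one whose N\'eron--Severi group is generated by $e+df$. Then one of $\pm(e+df)$ is an ample class $D$, and $\lambda\equiv\pm\kappa h$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:kummer}}\label{subsec:proofkummer}
Choose the data of Lemma~\ref{lmm:lattice}, and apply Theorem~\ref{thm:model}. Let $E$ be the smooth vector bundle underlying the bundles of the resulting component. We identify the smooth manifolds $K$ and $X$ by a deformation inducing $\gamma$. By Remark~\ref{rmk:lift} and Proposition~\ref{prp:transport}, for every very general K\"ahler class $\omega$ on $X$ there is a moduli space of stable projective bundles, of smooth type $\PP(E)$, with a connected component which is a HK manifold of type $K3^{[m]}$.

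We have $c_1(E)/\rk(E)=\gamma(\lambda)\in\QQ h+H^2(X;\ZZ)$. So after tensoring $E$ with a smooth line bundle we may assume that $c_1(E)\in\ZZ h$. Let $w$ be the mock Mukai vector of $E$. By Remark~\ref{rmk:lift}, our component is a connected component of $M_w(X,\omega)$.

We must check that one $w$ serves for all very general $\omega$. For this, choose the chains of twistor families in a fixed connected component of the Teichm\"uller space, in place of the marked moduli space. This is possible by the Global Torelli Theorem~\cite{Ver13}, which says that points with $\NS=0$ of such a component are determined by their periods. The identification of the full cohomology rings of $K$ and $X$ is then independent of $\omega$, and so is $w$.

Every $w$-generic class lies in an open chamber which contains very general classes, and stability is constant on the chamber by~\cite[Corollary~5.5]{OG24}. This proves the statement for $X$. For a deformation of $(X,h)$, compose $\gamma$ with the parallel transport along that deformation. \qed

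\subsection{Tensor products}
The next proof uses the Goursat--Kolchin--Ribet argument, familiar from the study of monodromy groups.

\begin{prp}\label{prp:amplify}
Let $X_0$ be a HK manifold with a K\"ahler class $\omega_0$. Suppose that $X_0$ carries uncountably many pairwise non isomorphic $\omega_0$ stable projective bundles with invariant discriminant. Then the conclusion of Theorem~\ref{thm:many} holds for every $X$ deformation equivalent to $X_0$.
\end{prp}
\begin{proof}
Stability is an open condition on the K\"ahler class~\cite[Chapter~5]{LT}. Considering a sequence of very general classes converging to $\omega_0$, we may assume that $\omega_0$ is very general. By Proposition~\ref{prp:transport} we may then assume that $\NS(X_0)=0$, so that stability does not depend on the K\"ahler class.

Let $\cP$ be one of the given bundles, with holonomy group $\prod H_j$ as in Lemma~\ref{lmm:holonomy}. The complexified adjoint representation of $H_j$ defines a stable direct summand of $End^0\cP$. We call these summands the \emph{factors} of $\cP$. They have $c_1=0$. By (V1), they carry connections with $SU(2)$-invariant curvature for every K\"ahler class. So their discriminants are invariant, by Remark~\ref{rmk:open}.

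A factor determines its HE connection, and hence the corresponding principal $H_j$-bundle with connection. The bundle $\cP$ is associated to the fibre product of these principal bundles by a projective representation. So the factors determine $\cP$ up to countably many choices, and uncountably many isomorphism classes of factors must occur. The moduli spaces of stable bundles on $X_0$ have only countably many isolated points in all. Therefore we can choose pairwise non isomorphic factors $\cA_1,\ldots,\cA_k$, of possibly different bundles $\cP$, with $\dim\Def(\cA_j)\ge1$.

Let $\mathfrak k$ be the holonomy Lie algebra of $\bigoplus\cA_j$; it is reductive. Each $\cA_j$ corresponds to the adjoint representation of a simple quotient $\mathfrak k\to\mathfrak h_j$. If two of these quotient maps had the same kernel, the two representations, and hence the two bundles, would be isomorphic. So the kernels are distinct and $\mathfrak k=\bigoplus\mathfrak h_j$. It follows that
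\[
\cA=\cA_1\otimes\cdots\otimes\cA_k
\]
has irreducible holonomy, so it is stable. It has $c_1=0$ and invariant discriminant.

Tensor product defines a map $\prod\Def(\cA_j)\to\Def(\cA)$. Its differential is injective, because $H^1(\cO_{X_0})=0$ and $\bigoplus End^0\cA_j$ is a direct summand of $End\,\cA$. So it is an embedding of germs, and $\dim\Def(\cA)\ge k$. Homeomorphisms preserve local dimension. Hence Proposition~\ref{prp:transport} and Remark~\ref{rmk:lift} give the required component on $X$ for very general K\"ahler classes. We pass to all $w$-generic classes as in Subsection~\ref{subsec:proofkummer}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:many}}
It remains to verify the hypothesis of Proposition~\ref{prp:amplify} for one manifold of each type. For type $\Kum_n$ it holds by Theorem~\ref{thm:model}. For type $K3^{[n]}$, the main theorem of~\cite{BB} provides polarized varieties with a $2n$-dimensional component of a moduli space of stable bundles whose discriminant is a multiple of $c_2$.

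For type OG10 we use~\cite[Theorem~5.8, Corollary~5.9 and its proof]{HS}. There is a projectively hyperholomorphic twisted vector bundle $\mathscr Q$ on a product $X_0\times Z$ of manifolds of type OG10, which is the kernel of a twisted derived equivalence. Moreover $\mathscr Q$ deforms along twistor paths which lead from $X_0$ to any manifold of type OG10. The restrictions $\mathscr Q_z$ are simple and pairwise non isomorphic, because $\mathscr Q$ defines an equivalence. Their projectivizations are also pairwise non isomorphic, because the Picard group of $X_0$ is discrete and torsion free. They inherit connections with $SU(2)$-invariant curvature, so they are stable. Their discriminant is a Hodge class on a very general deformation of $X_0$, so it is invariant. \qed

\end{document}
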